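\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assum}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\oH}{\overline H}
\newcommand{\uH}{\underline H}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\underline{\it Step #1.}\quad}
\newenvironment{proof}[1][Proof]{\noindent{\bf #1}\quad}{\hfill\rule{.22cm}{.22cm}\medskip}

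\title{Perron's Method for Nonlinear Elliptic Equations with Borel Boundary Data: a Path Dependent Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the resolutivity problem for bounded Borel data in the nonlinear Perron method. For fully nonlinear uniformly elliptic equations, convex or not, and for the $p$-Laplace equation, the indicator of every Borel set is resolutive in every bounded open set. In contrast, for Pucci's equation and for the $p$-Laplace equation with $p\neq2$, some bounded Borel function on the sphere is not resolutive. So Brelot's theorem survives for sets and fails for functions. Both proofs go through path-dependent subsolutions assembled from frozen problems. As an application, we describe when a robust superhedging price can be approximated from above by prices of lower semicontinuous claims.
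\end{abstract}

\noindent{\bf Key words:} Perron's method, resolutivity, viscosity solutions, path-dependent PDEs, $p$-harmonic measure, Borel determinacy.

\medskip
\noindent{\bf AMS subject classifications:} 31C45, 35D40, 35J60, 35J92, 91A15.

\section{Introduction}

This paper is about the decisive step of Perron's method, the equality of the upper and the lower solution. Fix a nonlinear elliptic equation in a bounded open set $\Om\subset\R^d$, and a bounded function $f$ on $\pa\Om$. The upper solution $\oH f$ is the infimum of the supersolutions which lie above $f$ at the boundary. The lower solution $\uH f$ is defined symmetrically. The function $f$ is called {\it resolutive} if
\begin{equation}\label{res}
\uH f=\oH f .
\end{equation}

Ren \cite{Ren} based the theory of elliptic path-dependent PDEs on an identity of this kind. Following Ekren, Touzi and Zhang \cite{ETZ}, he glued solutions of path-frozen equations into time-invariant sub- and supersolutions, and showed that the two envelopes agree when the domain is convex and the data are uniformly continuous. For the Laplace equation neither restriction is needed: by Brelot's theorem \cite{Brelot}, every bounded Borel function is resolutive in every bounded open set. For nonlinear equations the corresponding statement has remained unsettled even when nothing depends on the path.

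The question has been studied most for the $p$-Laplace equation, starting with Granlund, Lindqvist and Martio \cite{GLM}. Continuous functions are resolutive (Kilpel\"ainen \cite{Kil}), and so are bounded semicontinuous functions if every boundary point is regular \cite[Chapter 9]{HKM}. Bj\"orn, Bj\"orn and Shanmugalingam \cite{BBS} treated quasicontinuous Sobolev data and perturbations on sets of capacity zero. Linear arguments cannot go further, since $p$-harmonic measure is not subadditive even on null sets (Llorente, Manfredi and Wu \cite{LMW}). Two basic questions were left open; see \cite{HKM,BB} for background.
\begin{itemize}
\item[(Q1)] Is the indicator of every Borel set resolutive?
\item[(Q2)] Is every bounded Borel function resolutive?
\end{itemize}
We know of no earlier answer to either of them, even in a disc.

We prove that {\it the answer to {\rm(Q1)} is yes}. This holds in every bounded open set, for the $p$-Laplace equation and for all the uniformly elliptic equations of Assumption \ref{assum} below. We also prove that {\it the answer to {\rm(Q2)} is no}, in a ball of any dimension $d\ge2$, for every $p\ne2$ and for Pucci's equation.

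For (Q1) we enlarge the problem by letting subsolutions depend on the path, as in \cite{Ren}. On the path space, an adaptation of the auxiliary game of Martin \cite{Martin2} produces a subsolution or a supersolution with a prescribed value at a given point. For games on trees, such an argument already gives the regularity of the value on Borel sets \cite{Martin2,AFPS}. In a domain it does not, because a path may come close to one boundary point and then travel to another. The supremum over all histories therefore violates the boundary condition. The main new step removes the dependence on the path. It rests on a patching lemma, which glues nearly consistent local subsolutions with an arbitrarily small loss, in an arbitrary open set.

For (Q2) we use oscillations on widely separated scales, in the spirit of the gap series of Wolff \cite{Wolff} and of \cite{LMW}. In the language of games, the maximizing player may trigger a fair lottery at any scale, and may also postpone it as long as he likes. This option is worthless against the true payoff. Against a lower semicontinuous majorant of the payoff, a late lottery can no longer be lost, and the option has a definite value.

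Our theorems concern equations and data on $\R^d$; path dependence is the tool. We do not treat path-dependent generators or the case $p=\infty$.

Section \ref{sec:pre} collects the known results that we use. Section \ref{sec:def} introduces path-dependent subsolutions, and Section \ref{sec:main} states the theorems. They are proved in Sections \ref{sec:sets} and \ref{sec:counter}. Section \ref{sec:app} applies them to the uncertain volatility model. Two proofs are postponed to the appendix, Section \ref{sec:appendix}.

\section{Preliminary}\label{sec:pre}

Throughout, $d\ge2$, $\Om\subset\R^d$ is bounded and open, and $\delta(x):=\dist(x,\pa\Om)$. Coordinates are written $x=(x^1,\dots,x^d)$. We consider one of the equations
\begin{align}
-G(Du,D^2u)&=0,\label{eqG}\\
-\operatorname{div}\cA(Du)&=0,\qquad \cA(z):=|z|^{p-2}z,\quad 1<p<\infty.\label{eqp}
\end{align}
For $0<\lambda\le\Lambda$, let $\cM^+(\gamma):=\sup\{\operatorname{tr}(a\gamma):\lambda I\le a\le\Lambda I\}$ be Pucci's operator.

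\begin{assum}\label{assum}
$G(0,0)=0$, and there are $0<\lambda\le\Lambda$ and $L\ge0$ such that
$$G(z,\gamma)-G(z',\gamma')\le\cM^+(\gamma-\gamma')+L|z-z'|\quad\text{for all } z,z',\gamma,\gamma'.$$
\end{assum}

A {\it subsolution} is a bounded upper semicontinuous viscosity subsolution, and supersolutions are defined symmetrically. For \eqref{eqp} these are the bounded $p$-subharmonic and $p$-superharmonic functions \cite{JLM}. If $u$ solves one of our equations, then $-u$ solves the {\it dual equation}, which is of the same type.

We use the following standard facts and their counterparts for supersolutions. See \cite{CC,CCKS,IL} for \eqref{eqG} and \cite[Chapters 3, 6, 7]{HKM} for \eqref{eqp}. The constants $C$ and $\alpha\in(0,1)$ in (F3) and (F4) depend only on the equation, and $r\le1$.

\begin{itemize}
\item[(F1)] Constants are solutions, and may be added to subsolutions. If $u$ is a subsolution and $w$ a supersolution in a bounded open set $D$, with $\limsup u\le\liminf w$ at each point of $\pa D$, then $u\le w$. Conversely, a bounded upper semicontinuous function which satisfies this comparison against continuous solutions on all small balls is a subsolution.
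\item[(F2)] The maximum of two subsolutions is a subsolution. So is the upper relaxed limit $\limsup_{n\to\infty,\,x'\to x}u_n(x')$ of a uniformly bounded sequence of subsolutions.
\item[(F3)] The Dirichlet problem with continuous data is solvable in balls, and the strong maximum principle holds. A solution $u$ in $B(x,r)$ satisfies $|u(x')-u(x)|\le C\|u\|_\infty(|x'-x|/r)^\alpha$.
\item[(F4)] Suppose that, within $B(y,r)$, the complement of $D$ contains a cone with vertex $y\in\pa D$ and half-angle $\pi/4$. If $u\le m$ is a subsolution in $D\cap B(y,r)$, $m\ge0$, and $\limsup u\le0$ on $\pa D\cap B(y,r)$, then $u(x)\le Cm(|x-y|/r)^\alpha$.
\item[(F5)] If $R\ge0$ is smooth and $B$ is a ball, the problem $\cM^+(D^2b)+L|Db|=-R$ in $B$, $b=0$ on $\pa B$, has a solution $b\in C^2(B)$ with $0\le b\le C_B\|R\|_{L^d(B)}$.
\item[(F6)] Subsolutions of \eqref{eqp} are weak subsolutions in $W^{1,p}_{\rm loc}$. Conversely, the essential upper limit of a bounded weak subsolution is a subsolution. Bounded weak subsolutions satisfy Caccioppoli's inequality. A nonnegative one is bounded on $B(x,r)$ by a constant times its $L^p$ mean on $B(x,2r)$.
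\end{itemize}

We also need two deeper results.

\begin{thm}[Martin \cite{Martin1}; see {\cite[Theorem 20.5]{Kechris}}]\label{thm:martin}
Consider an infinite two-player game of perfect information, with arbitrary sets of moves, in which a legal move always exists. If the winning set is Borel for the product of the discrete topologies, then one of the players has a winning strategy.
\end{thm}

\begin{thm}[Wolff \cite{Wolff} for $p>2$, Lewis \cite{Lewis} for $p<2$]\label{thm:wolff}
Let $1<p<\infty$, $p\neq2$. There is a bounded Lipschitz function $\Phi(t,s)$ on $\R\times[0,\infty)$, $p$-harmonic for $s>0$ and $1$-periodic in $t$, such that $\Phi\to0$ as $s\to\infty$ and $\int_0^1\Phi(t,0)\,dt\ne0$.
\end{thm}

\section{Perron solutions and path-dependent subsolutions}\label{sec:def}

\begin{defn}
For a bounded function $f$ on $\pa\Om$, the upper class of $f$ consists of the supersolutions $w$ in $\Om$ with $\liminf_{x\to y}w(x)\ge f(y)$ for all $y\in\pa\Om$. The lower class consists of the subsolutions $u$ with $\limsup_{x\to y}u(x)\le f(y)$ for all $y\in\pa\Om$. We denote by $\oH f$ the infimum of the upper class and by $\uH f$ the supremum of the lower class.
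\end{defn}

By (F1), $\uH f\le\oH f$. By truncation, we may restrict both classes to functions bounded by any constant $C_0\ge\|f\|_\infty$. Admitting unbounded functions, as in \cite{HKM}, changes nothing.

For $x\in\Om$ put $B_x:=B(x,\delta(x)/2)$.

\begin{defn}\label{def:tree}
A {\rm path-dependent subsolution} is a rooted tree. Each node $\pi$ carries a point $x_\pi\in\Om$ and a solution $h_\pi$ in $B_\pi:=B_{x_\pi}$, continuous up to the boundary, with $|h_\pi|\le1$. We require that, for every $x\in\pa B_\pi$ with $h_\pi(x)>0$, the node $\pi$ has a child $\pi'$ such that
\begin{equation}\label{child}
|x-x_{\pi'}|\le\tfrac14\delta(x_{\pi'})\qquad\text{and}\qquad h_{\pi'}(x)\ge h_\pi(x).
\end{equation}
The tree {\rm avoids} $Z\subset\pa\Om$ if there is no infinite branch along which $x_\pi$ converges to a point of $Z$.
\end{defn}

A node stands for a polygonal path up to time change, and $h_\pi$ solves the problem frozen at its last vertex. Condition \eqref{child} is a one-sided form of the matching condition in \cite[Section 5]{Ren}.

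Let $\cF$ be a set of nodes and $D\subset\Om$ an open set. Denote by $\cF^D$ the set of nodes which can be reached from a node of $\cF$ by a descending chain, possibly of length zero, all of whose balls meet $D$. With $\sup\emptyset:=0$, define
$$u_{\cF,D}(x):=\sup\{h_\pi(x)^+:\ \pi\in\cF^D,\ x\in B_\pi\},\qquad x\in D.$$

\begin{lem}\label{lem:proj}
The function $u:=u_{\cF,D}$ is a continuous subsolution in $D$, with values in $[0,1]$.
\end{lem}

\begin{proof}
Fix $x_0\in D$ and let $\rho:=\min\{1,\dist(x_0,\pa D)\}/100$. Suppose that $\pi\in\cF^D$, $x\in\pa B_\pi\cap B(x_0,2\rho)$ and $h_\pi(x)>0$. Then the child given by \eqref{child} satisfies
\begin{equation}\label{big}
\pi'\in\cF^D\qquad\text{and}\qquad B_{\pi'}\supset B(x,\delta(x)/5)\supset B(x_0,10\rho).
\end{equation}

\step{1} We prove continuity. Let $x_1,x_2\in B(x_0,\rho)$ with $t:=|x_1-x_2|$ small, and let $\pi\in\cF^D$ with $x_1\in B_\pi$. If $\dist(x_1,\pa B_\pi)\ge t^{1/2}$, then $h_\pi(x_1)\le u(x_2)+Ct^{\alpha/2}$ by (F3). Otherwise take $y\in\pa B_\pi$ within $t^{1/2}$ of $x_1$. By \eqref{child}, \eqref{big} and (F3), we have $h_\pi\le u(x_2)+C_\rho t^{\alpha/4}$ on $\pa B_\pi\cap B(y,t^{1/4})$. Then (F4) gives the same bound at $x_1$, with a larger constant. Hence $u(x_1)\le u(x_2)+C_\rho t^{\alpha/4}$.

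\step{2} Let $B\subset B(x_0,\rho)$ be a ball, and let $s\in C(\overline B)$ be a solution with $s\ge u$ on $\pa B$. By (F1), $s\ge0$, and $s\ge h_{\pi'}$ on $\overline B$ for every $\pi'$ as in \eqref{big}. Now take any $\pi\in\cF^D$. We have $h_\pi\le u\le s$ on $\pa B\cap B_\pi$, and $h_\pi\le s$ on $\pa B_\pi\cap\overline B$ by \eqref{child}. So $h_\pi\le s$ in $B\cap B_\pi$. Thus $u\le s$ in $B$, and we conclude by (F1).
\end{proof}

\section{Main results}\label{sec:main}

\begin{thm}[Borel sets are resolutive]\label{thm:sets}
Consider equation \eqref{eqG} under Assumption \ref{assum}, or equation \eqref{eqp}. For every bounded open set $\Om$ and every Borel set $E\subset\pa\Om$, we have $\uH\one_E=\oH\one_E$.
\end{thm}

The function $\omega_x(E):=\oH\one_E(x)$ is the nonlinear harmonic measure of $E$.

\begin{cor}\label{cor}
In the setting of Theorem \ref{thm:sets},
$$\omega_x(E)=\sup\{\omega_x(K):K\subset E\text{ compact}\}=\inf\{\omega_x(O):O\supset E\text{ relatively open}\}.$$
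For equation \eqref{eqp}, we also have $\omega_x(E)+\omega_x(\pa\Om\setminus E)=1$.
\end{cor}

\begin{proof}
Let $u\le1$ be in the lower class of $\one_E$. The set $K:=\{y\in\pa\Om:\limsup_{x\to y}u\ge\e\}$ is a compact subset of $E$, and $u-\e$ is in the lower class of $\one_K$. Together with Theorem \ref{thm:sets}, this gives the first equality. The second follows in the same way from the upper class. Finally, \eqref{eqp} is its own dual, so $\oH\one_{\pa\Om\setminus E}=1-\uH\one_E$.
\end{proof}

\begin{thm}[Borel functions need not be resolutive]\label{thm:counter}
Consider equation \eqref{eqp} with $p\ne2$, or the equation $-\cM^+(D^2u)=0$ with $\lambda<\Lambda$. Assume that, near some boundary point, $\Om$ is the region above a $C^1$ graph; for instance, $\Om$ is a ball. Then there are a point $x_0\in\Om$ and a bounded function $f$ on $\pa\Om$, which is the pointwise upper limit of a sequence of continuous functions, such that
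$$\uH f(x_0)\le\tfrac1{100}<\tfrac18\le\oH f(x_0).$$
\end{thm}

\section{Resolutivity of Borel sets}\label{sec:sets}

\subsection{Patching local subsolutions}

\begin{lem}\label{lem:patch}
Let $D$ be a bounded open set and $W_1,\dots,W_n$ an open cover of $\overline D$. Let $u:D\to[0,1]$ be a continuous subsolution, $K\subset D$ a compact set and $\e>0$. Then there are compact sets $K_i\subset D\cap W_i$ and a number $\tau>0$ with the following property. Whenever $u_i$ are subsolutions in $D\cap W_i$ such that
$$0\le u_i\le u\ \text{ in }D\cap W_i,\qquad u_i\ge u-\tau\ \text{ on }K_i,$$
there is a subsolution $z$ in $D$ such that

\noindent{\rm(i)}\quad $0\le z\le u$ in $D$, and $z\ge u-\e$ on $K$;

\noindent{\rm(ii)}\quad $z=0$ on every open set $O\subset D$ such that $u_i=0$ on $O\cap W_i$ for all $i$.
\end{lem}

\begin{proof}
Choose $\theta_i\in C_c^\infty(W_i)$ with $0\le\theta_i\le1$, such that the sets $\{\theta_i=1\}$ cover $\overline D$. We shall choose an open set $D_0$ with $K\subset D_0\Subset D$ and $|D\setminus D_0|$ small. Then $K_i$ will be a compact neighborhood of $\overline D_0\cap\supp\theta_i$ in $D\cap W_i$, and $\tau$ will be chosen last.

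It suffices to construct $z$ in an arbitrary open set $D'\Subset D$ which contains a fixed neighborhood of $\overline D_0$, with choices independent of $D'$. Indeed, properties (i) and (ii) pass to the upper relaxed limit along an exhaustion of $D$. We treat \eqref{eqG} here, and \eqref{eqp} in the appendix.

Let $P_i:=2(1-\theta_i)^3$, so that $|DP_i|+|D^2P_i|\le CP_i^{1/3}$. Since $u_i-P_i\le-1$ outside $\supp\theta_i$, the function
$$U:=\max\big\{0,\ \max_i(u_i-P_i)\big\}$$
is well defined and upper semicontinuous in $D$. It satisfies $0\le U\le u$ and property (ii), and $U\ge u-\tau$ in $D_0$. Hence, if $U(x)=u_i(x)-P_i(x)$ at some $x\in D_0$, then $P_i(x)\le\tau$.

A test function touching $U$ from above touches either $0$ or one of the functions $u_i-P_i$. Therefore, in the viscosity sense,
$$G(DU,D^2U)\ge-C\tau^{1/3}\ \text{ in }D_0,\qquad G(DU,D^2U)\ge-C\ \text{ in }D.$$
The set $\overline{D'}\setminus D_0$ is compact and has measure at most $|D\setminus D_0|$. So we can find a smooth $R\ge0$ such that $G(DU,D^2U)\ge-R$ in $D'$ and $\|R\|_{L^d(B)}\le C(\tau^{1/3}+|D\setminus D_0|^{1/d})$, where $B\supset\overline D$ is a fixed ball. Let $b$ be given by (F5). By Assumption \ref{assum}, $z:=(U-b)^+$ is a subsolution in $D'$. It satisfies (ii), and it satisfies (i) when $|D\setminus D_0|$ and $\tau$ are small.
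\end{proof}

\subsection{Removing the dependence on the path}

\begin{prop}\label{prop:markov}
Suppose that a path-dependent subsolution with root $\pi_0$ avoids $Z\subset\pa\Om$, and let $x_0:=x_{\pi_0}$. Then $\uH\one_{\pa\Om\setminus Z}(x_0)\ge h_{\pi_0}(x_0)$.
\end{prop}

\begin{proof}
Fix $\e>0$. We divide the proof into three steps.

\step{1} We construct a finitely branching tree of {\it cells}. A cell $c$ consists of an open set $D_c\subset\Om$, a finite set of nodes $\cF_c$, a compact set $K_c\subset D_c$ and a number $\e_c>0$. We write $u_c:=u_{\cF_c,D_c}$. The only cell of level $0$ is $(\Om,\{\pi_0\},\{x_0\},\e)$.

Given a cell $c$ of level $m$, cover $\overline{D}_c$ by finitely many balls $W_i$ of diameter at most $2^{-m-1}$. By Lemma \ref{lem:proj}, we may apply Lemma \ref{lem:patch} to $(D_c,u_c,K_c,\e_c)$. This gives $K_i$ and $\tau$. Put $D_i:=D_c\cap W_i$.

Since $u_c$ is continuous and $K_i$ is compact, there is a finite set $\cF_i\subset\cF_c^{D_c}$ of nodes whose balls meet $D_i$, such that $u_{\cF_i,D_i}\ge u_c-\tau/2$ on $K_i$. Also $u_{\cF_i,D_i}\le u_c$ in $D_i$, because $\cF_i^{D_i}\subset\cF_c^{D_c}$. The children of $c$ are the cells $(D_i,\cF_i,K_i,\tau/2)$.

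\step{2} Fix $y\in Z$. We claim that there is a level $l$ at which every cell with $y\in\overline D_c$ has $\cF_c=\emptyset$.

Consider the pairs $(c,\pi)$ with $y\in\overline D_c$ and $\pi\in\cF_c$. There are finitely many at each level. Each pair $(c,\pi)$ of positive level has a predecessor $(c',\pi')$, where $c'$ is the parent of $c$, and $\pi$ is reached from $\pi'$ by a chain whose balls meet $D_{c'}$. If the claim were false, K\"onig's lemma would give an infinite sequence of consecutive pairs $(c_m,\pi_m)$.

Concatenate the corresponding chains. For $m\ge1$, every node $\pi$ from $\pi_m$ onwards has a ball which meets $D_{c_m}\subset\overline B(y,2^{-m})$. As $y\in\pa\Om$, this forces $\delta(x_\pi)\le2^{1-m}$ and $|x_\pi-y|\le2^{1-m}$. So the concatenation is an infinite branch converging to $y$, which is excluded.

There are finitely many cells of level $l$. Hence there is a neighborhood $O_y$ of $y$ such that $u_c=0$ in $O_y\cap D_c$ for all of them.

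\step{3} Fix $m$. For each cell $c$ of level at most $m$, we define a subsolution $z_c$ in $D_c$ such that
$$0\le z_c\le u_c\ \text{ in }D_c,\qquad z_c\ge u_c-\e_c\ \text{ on }K_c.$$
At level $m$ we take $z_c:=u_c$. Suppose that the functions are defined for the children of $c$. They are at most $u_c$, and at least $u_c-\tau$ on the respective sets $K_i$. So Lemma \ref{lem:patch} provides $z_c$.

Let $z^m$ be the function obtained at level $0$. Then $0\le z^m\le1$ and $z^m(x_0)\ge h_{\pi_0}(x_0)-\e$. If $y\in Z$ and $m\ge l$, then Step 2 and Lemma \ref{lem:patch} (ii), applied level by level, show that $z^m=0$ in $O_y\cap\Om$. Therefore the upper relaxed limit of $(z^m)$ belongs to the lower class of $\one_{\pa\Om\setminus Z}$. Its value at $x_0$ is at least $h_{\pi_0}(x_0)-\e$.
\end{proof}

\subsection{Proof of $\uH\one_E=\oH\one_E$}

\begin{proof}[Proof of Theorem \ref{thm:sets}]
Fix $x_0\in\Om$ and $v_0\in(0,1)$. It is enough to show that $\uH\one_E(x_0)\ge v_0$ or $\oH\one_E(x_0)\le v_0$. We use the following version of the game in \cite{Martin2}.

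At the position $(x_n,v_n)$, Player I chooses a continuous function $g:\pa B_{x_n}\to[0,1]$ such that the solution in $B_{x_n}$ with data $g$ is at least $v_n$ at $x_n$. Player II then chooses $x_{n+1}\in\pa B_{x_n}$ with $g(x_{n+1})>0$, and $v_{n+1}:=g(x_{n+1})$. Legal moves always exist, since $v_n>0$. Player II wins if and only if $(x_n)$ converges to a point of $\pa\Om\setminus E$. This is a Borel condition, so Theorem \ref{thm:martin} applies.

\step{1} Suppose that Player I has a winning strategy. Take as nodes the finite plays consistent with it. At a node with position $(x_n,v_n)$, let $x_\pi:=x_n$, and let $h_\pi$ be the solution whose data the strategy prescribes. This is a path-dependent subsolution which avoids $\pa\Om\setminus E$. Proposition \ref{prop:markov} gives $\uH\one_E(x_0)\ge v_0$.

\step{2} Suppose that Player II has a winning strategy. Fix $\e\in(0,1/6)$ and put $\e_n:=2^{-n}\e$. Take as nodes the finite plays consistent with her strategy. At a node $\pi$ with position $(x_n,v_n)$, define on $\pa B_{x_n}$
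$$\phi(x):=\inf\{g(x):\ g\text{ is legal and Player II answers }x\},\qquad \inf\emptyset:=1,$$
$$g_\pi(x):=\inf_{x'\in\pa B_{x_n}}\big(\phi(x')+\ell\,|x-x'|\big).$$
By (F3), we can take $\ell$ so large that the following holds whenever $x,x'\in\pa B_{x_n}$ and $|x-x'|\le1/\ell$: we have $|x-x'|\le\delta(x')/4$, and every $[0,1]$-valued solution in $B_{x'}$ varies by at most $\e_n$ between $x'$ and $x$. The function $g_\pi$ is Lipschitz, and $0\le g_\pi\le\phi\le1$. Let $s_\pi$ be the solution in $B_{x_n}$ with data $g_\pi$. We claim that
\begin{equation}\label{dual}
s_\pi(x_n)<v_n+\e_n .
\end{equation}
Otherwise $g:=(g_\pi-\e_n)^+$ is legal. The answer $x$ satisfies $g(x)>0$, and so $\phi(x)\le g(x)=g_\pi(x)-\e_n<\phi(x)$, which is absurd.

Now let $x\in\pa B_{x_n}$ with $g_\pi(x)<1-\e_n$. Choose $x'$ such that $\phi(x')+\ell|x-x'|<g_\pi(x)+\e_n<1$. Then $|x-x'|\le1/\ell$, and some legal $g$ with $g(x')<g_\pi(x)+\e_n$ is answered by $x'$. Let $\pi'$ be the corresponding child. Applying \eqref{dual} at $\pi'$, we get
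$$s_{\pi'}(x)\le s_{\pi'}(x')+\e_n\le g(x')+2\e_n\le s_\pi(x)+3\e_n .$$
It follows that $h_\pi:=1-s_\pi-6\e_n$ defines a path-dependent subsolution of the dual equation. Its infinite branches are plays won by Player II, so it avoids $E$.

For the dual equation, the lower Perron solution of $\one_{\pa\Om\setminus E}$ is $1-\oH\one_E$. Proposition \ref{prop:markov} and \eqref{dual} therefore give $1-\oH\one_E(x_0)\ge1-v_0-7\e$. It remains to let $\e\to0$.
\end{proof}

\section{A Borel function which is not resolutive}\label{sec:counter}

In this section the equation is as in Theorem \ref{thm:counter}. It is invariant under rigid motions, dilations, and the maps $u\mapsto au+b$ with $a\ge0$.

\subsection{Preliminary: the periodic problem in a half-space}

Let $\T:=\R/\mathbb Z$ and $\R^d_+:=\{x^d>0\}$. The next lemma is proved in the appendix.

\begin{lem}\label{lem:cell}
For each $g\in C(\T)$ there is a bounded solution $U_g$ in $\R^d_+$, with boundary values $g(x^1)$, such that:

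\noindent{\rm(i)}\quad every supersolution in $\R^d_+$ which lies above $g(x^1)$ at the boundary lies above $U_g$, and symmetrically for subsolutions;

\noindent{\rm(ii)}\quad there is a number $Tg$ with $|U_g(x)-Tg|\le C\|g\|_\infty/x^d$.

\noindent The functional $T$ is monotone and translation invariant, and $T(ag+b)=aTg+b$ for $a\ge0$. If $g\not\equiv0$, then $g\ge0$ implies $Tg>0$, and $g\le0$ implies $Tg<0$. Finally, $T$ is not concave.
\end{lem}

In particular, $T$ is $1$-Lipschitz for the uniform norm. Nonlinearity enters the construction only through the following consequence.

\begin{lem}\label{lem:g}
There are $M\ge1$ and $g_0,g_1,g_*\in C(\T)$, with $|g_0|,|g_1|\le M$, such that
$$Tg_0=0,\quad Tg_1=1,\quad T(g_0-sg_1)\ge0\ \text{ for }s\in[0,1],\qquad Tg_*=0,\quad T\big((g_*-M)^+\big)\ge1 .$$
\end{lem}

\begin{proof}
Since $T$ is not concave, there are $\varphi,\psi\in C(\T)$ such that $k(s):=T(\varphi+s\psi)$ falls below its chord on $[0,1]$. By adding a constant to $\psi$, we may assume that $k(0)=k(1)$. Then $k$ attains its minimum over $[0,1]$ at some $s_0\in(0,1)$, and $\sigma:=k(1)-k(s_0)>0$. Put
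$$g_0:=\frac{\varphi+s_0\psi-k(s_0)}{s_0\sigma},\qquad g_1:=\frac{\varphi+\psi-k(s_0)}{\sigma}.$$
Then $Tg_0=0$ and $Tg_1=1$. For $s\in[0,1]$ and $s':=ss_0$, we have
$$s_0\sigma\,T(g_0-sg_1)=(1-s')\Big[k\Big(\frac{s_0-s'}{1-s'}\Big)-k(s_0)\Big]\ge0 .$$
Let $M\ge1$ be a bound for $|g_0|$ and $|g_1|$. The function $g_1-1$ is not identically zero, since $T(g_0-1)<0$. As $T(g_1-1)=0$, its positive part is not identically zero, and so $T((g_1-1)^+)>0$. Hence $g_*:=\ell(g_1-1)$ has the required properties for large $\ell$.
\end{proof}

\subsection{Descent to the boundary}

After a rigid motion, $\Om$ coincides near the origin with $\{x^d>\gamma(x^1,\dots,x^{d-1})\}$, where $\gamma\in C^1$, $\gamma(0)=0$ and $|D\gamma|\le1$. We call $x^d-\gamma(x^1,\dots,x^{d-1})$ the {\it height} of $x$.

For $a\in C(\T^{k+1})$, we denote by $Ta\in C(\T^k)$ the result of applying $T$ in the last variable. Given integers $\nu_1,\nu_2,\dots$ and $a\in C(\T^k)$, we write
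$$a[x]:=a(\nu_1x^1,\dots,\nu_kx^1).$$

\begin{lem}\label{lem:descent}
Let $C_0>0$. For each $k\ge0$, let $\e_k>0$ and let $\cC_k\subset C(\T^k)$ be a finite set. There are integers $\nu_k$, radii $r_k$ with $r_{k+1}\le r_k/2$, and sets $\Sigma_k\subset\Om$ with $\Sigma_0=\{x_0\}$ and $\sup_{\Sigma_k}\delta\to0$, such that:

\noindent{\rm(i)}\quad $|a[x]-a[x']|\le\e_k$ if $a\in\cC_k$ and $|x-x'|\le2r_k$;

\noindent{\rm(ii)}\quad if $w$ is a supersolution in $\Om$ with $|w|\le C_0$, $x\in\Sigma_k$ and $a\in\cC_{k+1}$, then there is $x'\in\Sigma_{k+1}$ with $|x'-x|\le r_k$ and
$$w(x')-a[x']\le w(x)-(Ta)[x]+\e_k .$$
For subsolutions, the same holds with the inequality reversed and $-\e_k$ in place of $\e_k$.
\end{lem}

\begin{proof}
We choose $r_k$, a height $h_k\le\min\{r_k/4,h_{k-1}/2\}$, and $\nu_{k+1}$, in this order. We take $r_0$ so small that $\Om$ is described by the graph in $B(0,10r_0)$, and we let $x_0:=(0,\dots,0,h_0)$. The set $\Sigma_k$ consists of the points of height $h_k$ within distance $r_0+\dots+r_{k-1}$ of $x_0$. We only write the argument for supersolutions.

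Given $x$ and $a$, put $g:=a(\nu_1x^1,\dots,\nu_kx^1,\cdot)$. These functions range in a compact subset of $C(\T)$ which does not depend on the $\nu_j$. Choose $r_k$ so small that (i) holds and that, whatever $\nu:=\nu_{k+1}$ is,
$$|a[x']-g(\nu x'^1)|\le\e_k/3\quad\text{for }|x'-x|\le r_k .$$
Let $c$ be the minimum of $w(x')-g(\nu x'^1)$ over the points $x'\in\overline B(x,r_k)$ of height $h_{k+1}$. It is attained, and it is bounded in terms of $C_0$ and $\cC_{k+1}$. It suffices to show that
\begin{equation}\label{goal}
w(x)\ge Tg+c-2\e_k/3 .
\end{equation}

We claim that there is $R$ such that, for all large $\nu$,
\begin{equation}\label{layer}
w\ge Tg+c-\e_k/3\quad\text{at the points of }B(x,r_k/2)\text{ of height }h_{k+1}+R/\nu,
\end{equation}
uniformly in $w$, $x$, $a$ and $h_{k+1}\in(0,h_k/2]$.

Suppose that, for a given $R$, this fails along a sequence $\nu\to\infty$. Rescale $w-c$ by the factor $\nu$ around the point of height $h_{k+1}$ which lies below the offending point. Along a subsequence, the rescaled graphs converge to a hyperplane $\Pi$ through $0$ with slope at most $1$, and the translated functions $g$ converge uniformly to some $g_\infty$. The lower relaxed limit $w_\infty$ is a bounded supersolution above $\Pi$. By (F4), it lies above $g_\infty(x^1)$ on $\Pi$. Moreover,
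$$w_\infty(0,\dots,0,R)\le Tg_\infty-\e_k/3 .$$
The restriction of $x^1$ to $\Pi$ has gradient of norm at least $1/\sqrt2$, and the point $(0,\dots,0,R)$ is at distance at least $R/\sqrt2$ from $\Pi$. After a rotation and a dilation, Lemma \ref{lem:cell} gives $w_\infty(0,\dots,0,R)\ge Tg_\infty-2C\|g_\infty\|_\infty/R$. For large $R$ this is a contradiction, and \eqref{layer} is proved.

Take $\nu$ so large that also $R/\nu<h_k/2$, and apply (F4) in the region of heights greater than $h_{k+1}+R/\nu$. We obtain $w(x)\ge Tg+c-\e_k/3-C(h_k/r_k)^\alpha$, where $C$ does not depend on $h_k$ or $\nu$. So \eqref{goal} holds if $h_k$ was chosen small enough.
\end{proof}

\subsection{Construction of the boundary function}

Let $M,g_0,g_1,g_*$ be as in Lemma \ref{lem:g}. Set
$$\eta:=\tfrac1{100},\qquad \e_k:=2^{-k-1}\eta,\qquad \eta_n:=2^{-n-1}\eta,\qquad \beta_n:=\tfrac12e^{-4M^2}\eta_n,\qquad C_0:=2+M+\|g_*\|_\infty .$$
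Choose integers $N_n\ge4M^2$ such that
\begin{equation}\label{Nn}
\beta_n\exp\big(\eta_n\sqrt{N_n}\big)>2C_0+1 .
\end{equation}
We divide the indices into blocks by setting $k_0:=0$, $l_n:=k_n+N_n$ and $k_{n+1}:=l_n+1$. For $k_n\le k\le l_n$, define functions of $(t_1,\dots,t_k)\in\T^k$ by
$$\Delta_k:=\frac1{N_n}\sum_{i=k_n+1}^kg_0(t_i),\qquad q_k:=\frac1{N_n}\sum_{i=k_n+1}^kg_1(t_i).$$
Fix continuous functions $\kappa,\rho:\R\to[0,1]$ such that $\kappa=1$ on $[-1,1]$, $\kappa=0$ outside $(-2,2)$, $\rho=0$ on $(-\infty,\frac12]$ and $\rho=1$ on $[\frac34,\infty)$. Define $v_k\in C(\T^k)$ by $v_0:=0$ and
\begin{equation}\label{v}
v_k:=v_{k_n}+\kappa(v_{k_n})\Delta_k\quad(k_n<k\le l_n),\qquad
v_{k_{n+1}}:=v_{l_n}+\kappa(v_{k_n})\,\rho(q_{l_n})\,g_*(t_{k_{n+1}}).
\end{equation}
The last term is the lottery, and the counter $q_{l_n}$ triggers it. Since $Tg_0=Tg_*=0$, and since $v_k$ no longer moves once $|v_{k_n}|\ge2$, we have
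$$Tv_{k+1}=v_k\qquad\text{and}\qquad|v_k|\le C_0 .$$

We need two auxiliary sequences, which will serve to keep the counter low and to push it high. For $k=k_n+j$ with $0\le j\le N:=N_n$, let
\begin{align*}
a_k&:=-\beta_n\big(1+4M^2/N\big)^{N-j}\Big(e^{-\sqrt N\Delta_k}+e^{-\sqrt N(\Delta_k-q_k)}\Big),\\
b_k&:=-\beta_n\big(1+4M^2/N\big)^{N-j}e^{-\sqrt N(q_k-j/N)} .
\end{align*}
Then $a_{k_n},b_{k_n}\ge-\eta_n$. Moreover,
\begin{equation}\label{sub}
Ta_{k+1}\ge a_k\quad\text{and}\quad Tb_{k+1}\ge b_k\qquad\text{for }k_n\le k<l_n .
\end{equation}
To see this, let $X$ and $Y$ be the two exponentials in $a_k$, and put $s:=Y/(X+Y)$. Since $e^{-x}\le1-x+x^2$ for $|x|\le1$,
$$-Xe^{-g_0/\sqrt N}-Ye^{-(g_0-g_1)/\sqrt N}\ge(X+Y)\Big(-1-\frac{4M^2}N+\frac{g_0-sg_1}{\sqrt N}\Big).$$
Applying $T$ and using $T(g_0-sg_1)\ge0$, we obtain the first inequality in \eqref{sub}. The second follows in the same way from $T(g_1-1)=0$.

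Finally, apply Lemma \ref{lem:descent} with $\cC_k:=\{v_k,\ q_k,\ a_k,\ b_k,\ 0,\ (g_*(t_k)-M)^+\}$, omitting the last function when $k=0$. Define
$$f(y):=\limsup_{k\to\infty}v_k[y],\qquad y\in\pa\Om .$$

\subsection{Proof of $\uH f\ne\oH f$}

\begin{proof}[Proof of Theorem \ref{thm:counter}]
All functions in the two Perron classes are taken bounded by $C_0$. Iterating Lemma \ref{lem:descent} (ii) produces points $x_k\in\Sigma_k$ which converge to some $y\in\pa\Om$, with $|y-x_k|\le2r_k$. By Lemma \ref{lem:descent} (i), we then have $f(y)=\limsup_kv_k[x_k]$.

\step{1} Let $u$ be in the lower class of $f$. Descending from $x_0$ with the functions $v_k$, we get $u(x_k)-v_k[x_k]\ge u(x_0)-\eta$ for all $k$. Hence
$$f(y)\ge\limsup_k u(x_k)\ge f(y)+u(x_0)-\eta .$$
This shows that $\uH f(x_0)\le\eta$.

Let $w$ be in the upper class of $f$. The same argument, started at any point of $\Sigma_k$, gives
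\begin{equation}\label{above}
w(x)\ge v_k[x]-\eta\qquad\text{for all }k\text{ and all }x\in\Sigma_k .
\end{equation}
We now assume that $w(x_0)\le\frac18$ and derive a contradiction.

\step{2} We describe the passage through one block. Start from $x\in\Sigma_{k_n}$, and apply Lemma \ref{lem:descent} (ii) $N_n$ times with the functions $a_k$. By \eqref{sub}, we reach $x'\in\Sigma_{l_n}$ with
$$w(x')-a_{l_n}[x']\le w(x)+\eta_n+\sum_{k_n\le k<l_n}\e_k .$$
Since $a_{l_n}\le0$, we deduce that
\begin{equation}\label{wblock}
w(x')\le w(x)+\eta_n+\sum_{k_n\le k<l_n}\e_k .
\end{equation}
We also deduce that $-a_{l_n}[x']\le2C_0+1$. By \eqref{Nn}, this implies
\begin{equation}\label{low}
\Delta_{l_n}[x']\ge-\eta_n\qquad\text{and}\qquad q_{l_n}[x']\le\Delta_{l_n}[x']+\eta_n .
\end{equation}
If we use the functions $b_k$ instead, we reach a point $x'\in\Sigma_{l_n}$ which satisfies \eqref{wblock} and
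\begin{equation}\label{high}
q_{l_n}[x']\ge1-\eta_n .
\end{equation}

\step{3} Here we postpone the lottery forever. Put $s_n:=\sum_{k<k_n}\e_k+\sum_{m<n}\eta_m\le2\eta$. We construct points $y_n\in\Sigma_{k_n}$, with $y_0=x_0$ and $|y_{n+1}-y_n|\le\sum_{k_n\le k<k_{n+1}}r_k$, such that
\begin{equation}\label{inv}
w(y_n)\le\tfrac18+s_n\qquad\text{and}\qquad v_{k_n}[y_n]\ge-s_n .
\end{equation}
Suppose that $y_n$ is given. By \eqref{above}, \eqref{inv} and Lemma \ref{lem:descent} (i),
\begin{equation}\label{range}
-3\eta\le v_{k_n}[x]\le\tfrac18+4\eta,\quad\text{and so }\kappa(v_{k_n}[x])=1,\qquad\text{whenever }|x-y_n|\le2r_{k_n}.
\end{equation}
Take $x'$ satisfying \eqref{wblock} and \eqref{low} with $x=y_n$. Apply Lemma \ref{lem:descent} (ii) once more, with the function $0$. This gives $y_{n+1}\in\Sigma_{k_{n+1}}$ with $w(y_{n+1})\le w(x')+\e_{l_n}\le\frac18+s_{n+1}$.

By \eqref{v}, \eqref{above} and \eqref{range},
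$$\Delta_{l_n}[x']=v_{l_n}[x']-v_{k_n}[x']\le w(x')+4\eta\le\tfrac18+6\eta .$$
Then \eqref{low} and Lemma \ref{lem:descent} (i) give $q_{l_n}[y_{n+1}]\le\frac18+8\eta<\frac12$. So the lottery is not triggered, and
$$v_{k_{n+1}}[y_{n+1}]=v_{l_n}[y_{n+1}]\ge v_{k_n}[y_n]-\e_{k_n}-\eta_n-\e_{l_n}\ge-s_{n+1}.$$
This completes the induction.

The points $y_n$ converge to some $y\in\pa\Om$, and $f(y)\ge-2\eta$ by \eqref{inv}. Since $w$ is in the upper class, we have $w\ge-3\eta$ near $y$. Hence we can fix $n$ such that
\begin{equation}\label{floor}
w\ge-3\eta\quad\text{in }\Om\cap\overline B(y_n,2r_{k_n}).
\end{equation}

\step{4} Now we trigger the lottery of block $n$. Starting from $y_n$, take $x'$ satisfying \eqref{wblock} and \eqref{high}. In particular, $w(x')\le\frac18+2\eta$. Apply Lemma \ref{lem:descent} (ii) with the function $(g_*-M)^+$. We obtain $x''\in\Sigma_{k_{n+1}}$ such that, with $t:=\nu_{k_{n+1}}x''^1$,
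\begin{equation}\label{last}
w(x'')-(g_*(t)-M)^+\le w(x')-1+\eta\le-\tfrac78+3\eta .
\end{equation}
We have $|x''-y_n|\le2r_{k_n}$ and $q_{l_n}[x'']\ge\frac34$. As $|\Delta_{l_n}|\le M$, it follows from \eqref{v} and \eqref{range} that $v_{k_{n+1}}[x'']\ge g_*(t)-M-3\eta$. Combining \eqref{above} with \eqref{floor}, we get
$$w(x'')\ge(g_*(t)-M)^+-4\eta .$$
This contradicts \eqref{last}. Therefore $\oH f(x_0)\ge\frac18$.
\end{proof}

\section{Superhedging under uncertain volatility}\label{sec:app}

We return to the model which motivated \cite{Ren}, in dimension $d\ge2$ and with zero interest rate. Let $\Om$ be convex and $x\in\Om$. Let $\cP$ be the set of laws of continuous martingales $X$ with $X_0=x$ and $2\lambda I\,dt\le d\langle X\rangle_t\le2\Lambda I\,dt$, and let $\tau_\Om$ be the exit time from $\Om$. The robust price of the claim $f(X_{\tau_\Om})$ is
$$V(f):=\sup_{\mathbb P\in\cP}\mathbb E^{\mathbb P}\big[f(X_{\tau_\Om})\big];$$
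see \cite{DM,NN} for its meaning as a superhedging cost. Perron solutions now refer to $-\cM^+(D^2u)=0$.

\begin{prop}
For every bounded Borel function $f$ on $\pa\Om$,
$$V(f)=\uH f(x)\qquad\text{and}\qquad\inf\{V(g):\ g\ge f\text{ bounded and lower semicontinuous}\}=\oH f(x).$$
Consequently, $V(\one_E)=\inf\{V(\one_O):O\supset E\text{ relatively open}\}$ for every Borel set $E$. If $\lambda<\Lambda$ and $\Om$ is a ball, there are $x$ and $f$ for which the infimum in the display is strictly larger than $V(f)$.
\end{prop}

\begin{proof}
For continuous $g$, the classical verification theorem gives $V(g)=\uH g(x)=\oH g(x)$. The set $\cP$ is weakly compact. Under each $\mathbb P\in\cP$, the exit point is an almost surely continuous function of the path, because $X$ crosses a supporting hyperplane of $\Om$ immediately after $\tau_\Om$. So the exit laws form a weakly compact set.

Let $g$ be bounded and upper semicontinuous, and take continuous functions $g_n\downarrow g$. Then $V(g_n)\downarrow V(g)$ by compactness. The solutions with data $g_n$ are in the upper class of $g$, and their limit is in the lower class. Hence $V(g)=\uH g(x)=\oH g(x)$. The same identity holds for lower semicontinuous $g$, by increasing approximation.

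The boundary upper limit of a function in the lower class of $f$ is an upper semicontinuous minorant of $f$. So $\uH f(x)$ is the supremum of $V(g)$ over such minorants $g$. By the regularity of each exit law, this supremum equals $V(f)$. The formula for $\oH f$ follows in the same way from the upper class. The last two claims are then Corollary \ref{cor} and Theorem \ref{thm:counter}.
\end{proof}

\section{Appendix}\label{sec:appendix}

\begin{proof}[Proof of Lemma \ref{lem:patch} for equation \eqref{eqp}]
We keep the notation from the beginning of the proof, and we may assume that $\e_1:=\e/4\le1/2$. Choose $r>0$ such that, for each $x\in K$, we have $B(x,3r)\subset D$ and $u$ oscillates by at most $\e_1$ in $B(x,2r)$. We require that $D_0$ contain all the balls $B(x,2r)$, and that $\tau\le\e_1/2$.

Fix an integer $m\ge p$ and put $\eta_i:=\theta_i^m/\sum_j\theta_j^m$. In $D$ we have $\sum_i\eta_i=1$ and $|D\eta_i|\le C\eta_i^{1-1/p}$. Take $\zeta_i\in C_c^\infty(W_i)$ with $0\le\zeta_i\le1$ and $\zeta_i=1$ on $\supp\theta_i$. Set
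$$\psi:=\max_i\zeta_iu_i\in W^{1,p}(D').$$
This function is upper semicontinuous, $0\le\psi\le u$, and $\psi\ge u-\tau$ in $D_0$.

Let $z$ minimize $\int_{D'}|Dz|^p$ under the constraints $z\le\psi$ and $z-\psi\in W^{1,p}_0(D')$. By truncation, $z\ge0$. The function $z$ is a weak subsolution, and we take its representative from (F6). Then $0\le z\le\psi$ everywhere, which gives (ii) and the first part of (i). Minimality also gives
\begin{equation}\label{vi}
\int\cA(Dz)\cdot D\xi\ge0\qquad\text{for all }\xi\in W^{1,p}(D')\text{ such that }0\le\xi\le C(\psi-z)\text{ for some }C.
\end{equation}
Such functions $\xi$ belong to $W_0^{1,p}(D')$. It remains to bound $z$ from below on $K$.

\step{1} We use the classical device of a convex change of unknown, which makes the inequalities strict. Put
$$\varphi(s):=s-\e_1s(1-s),\qquad\chi(s):=s+\e_1s(1-s),\qquad w_i:=\big(\varphi(u_i)-\chi(z)\big)^+.$$
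On $[0,1]$ we have $\varphi\le\chi$ and $\frac12\le\varphi',\chi'\le\frac32$. Hence $0\le w_i\le1$ and $\eta_iw_i\le2(\psi-z)$.

Test the inequality for $u_i$ with $\varphi'(u_i)^{p-1}w_i\eta_i$, and \eqref{vi} with $\chi'(z)^{p-1}w_i\eta_i$. Subtract, and sum over $i$. Writing $Y_i:=\cA(D\varphi(u_i))-\cA(D\chi(z))$, we have $Y_i\cdot Dw_i\ge0$ by the monotonicity of $\cA$. Since $\varphi''=-\chi''=2\e_1$, we obtain, for some $c=c(p)>0$,
\begin{equation}\label{energy}
c\,\e_1J\le-\int_{D'}\sum_iw_i\,Y_i\cdot D\eta_i,\qquad\text{where}\quad J:=\sum_i\int_{D'}\big(|Du_i|^p+|Dz|^p\big)w_i\eta_i .
\end{equation}

\step{2} We show that $J$ is small. By Young's inequality and the bound on $D\eta_i$, the part of the integral in \eqref{energy} over $D'\setminus D_0$ is at most $\frac12c\,\e_1J+C|D\setminus D_0|$. Here $C$ depends on $\e_1$ and on the partition, but not on $D_0$ or $D'$.

Next we fix $D_0$ and consider the integral over $D_0$. Take a cutoff function $\zeta\ge0$, supported in $K_i$ and equal to $1$ on $\overline D_0\cap\supp\theta_i$. Test the inequality for $u$ with $(u-u_i)\zeta$, and the inequality for $u_i$ with $(u_i-u+\tau)\zeta$. Adding the two and using Caccioppoli's inequality, we get
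$$\int\zeta\,\big(\cA(Du)-\cA(Du_i)\big)\cdot D(u-u_i)\le C\tau .$$
Hence $Du_i\to Du$ in $L^p(D_0\cap\supp\theta_i)$ as $\tau\to0$, uniformly over all admissible $u_i$. Also, $Dz$ is bounded in $L^p(D_0)$ by Caccioppoli's inequality.

So, up to an error which vanishes as $\tau\to0$, we may replace each $u_i$ by $u$ in the integral over $D_0$. After this replacement the integrand is zero, because $\sum_iD\eta_i=0$. Thus $J$ is as small as we wish if we first take $|D\setminus D_0|$ small, and then $\tau$ small.

\step{3} The function $S:=\sum_i\eta_iw_i^2$ belongs to $W^{1,p}_0(D')$, and
$$|DS|\le C\sum_i\eta_iw_i\big(|Du_i|+|Dz|\big)+\Big|\sum_iw_i^2D\eta_i\Big| .$$
The last term is bounded, and it is at most $C\tau$ in $D_0$. Since $\eta_iw_i\le1$, Poincar\'e's inequality gives
$$\int_{D'}S^p\le C\big(J+\tau^p+|D\setminus D_0|\big).$$
On the set $N:=\{x\in D_0:z<u-2\e_1\}$ we have $w_i\ge u_i-z-\e_1/2\ge\e_1$ wherever $\eta_i>0$, and so $S\ge\e_1^2$. Therefore $|N|$ is as small as we wish.

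Let $x\in K$ and $k:=u(x)-3\e_1$. In $B(x,2r)$ we have $\psi\ge k+\e_1$. So we may use \eqref{vi} with $\xi=\zeta\min\{(k-z)^+/t,1\}$, for any nonnegative $\zeta\in C_c^\infty(B(x,2r))$. Letting $t\downarrow0$, we see that $(k-z)^+$ is a weak subsolution in $B(x,2r)$. It is bounded by $1$ and vanishes outside $N$. By (F6), it is at most $\e_1$ in $B(x,r)$ when $|N|$ is small. Hence $z(x)\ge u(x)-4\e_1=u(x)-\e$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cell}]
Fix $m\ge\|g\|_\infty$. Let $U^+$ be the supremum of the subsolutions in $\R^d_+$ which are bounded by $m$ and lie below $g(x^1)$ at the boundary. Let $U^-$ be the corresponding infimum of supersolutions. By Perron's method and local barriers, both are solutions, continuous up to the boundary, with boundary values $g(x^1)$. In particular $U^-\le U^+$. By extremality, they depend only on $(x^1,x^d)$ and are $1$-periodic in $x^1$. The interior gradient estimate gives $|DU^\pm|\le Cm/x^d$.

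We show that $U^+=U^-$. For Pucci's equation, $U^+-U^--\e x^d$ is a periodic subsolution which vanishes on the boundary and tends to $-\infty$. By the strong maximum principle it is nonpositive, for every $\e>0$.

For \eqref{eqp}, let $w:=(U^+-U^--\e)^+$, which vanishes near the boundary. Test both equations over one period with $w\zeta(x^d)$, where $\zeta$ equals $1$ on $[0,R]$ and decreases linearly to $0$ at $2R$. The gradient estimate gives
$$\int\zeta\,\big(\cA(DU^+)-\cA(DU^-)\big)\cdot Dw\le CR^{1-p}.$$
Letting $R\to\infty$, we get $Dw=0$, and so $w=0$.

It follows that the bounded periodic solution $U_g:=U^+=U^-$ is unique and independent of $m$. This proves (i).

By (i), applied in $\{x^d>s\}$ with constant data, the maximum of $U_g$ on $\{x^d=s\}$ is nonincreasing in $s$, and the minimum is nondecreasing. Their difference is at most $C\|g\|_\infty/s$. This defines $Tg$ and proves (ii). Monotonicity and the invariance properties follow from (i). The strict inequalities follow from the strong maximum principle and the monotonicity in $s$ just shown.

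It remains to prove that $T$ is not concave. For \eqref{eqp}, $T$ is odd. If it were concave, it would be linear. Being positive, normalized and translation invariant, it would then be the Lebesgue mean, contrary to Theorem \ref{thm:wolff}.

For Pucci's equation, take $g(t):=\cos2\pi t$ and $W:=e^{-2\pi x^d}\cos2\pi x^1$. Since $W$ is harmonic, $D^2W\ne0$ and $\lambda<\Lambda$, we have $\cM^+(D^2W)>0$. Therefore $U_g\ge W$ and $U_g\not\equiv W$. Moreover $U_g$ is superharmonic, so $U_g\ge W+c$ on $\{x^d=1\}$ for some $c>0$. By (i), this inequality persists for $x^d>1$, and $Tg\ge c$. As $-g$ is a translate of $g$, we obtain $Tg+T(-g)>0=2T0$.
\end{proof}

\end{document}
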